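# Reconstruction of constant-depth circuits and multilinear formulas by Nyström completion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Circuit reconstruction asks for an arithmetic circuit computing an unknown polynomial $f$ in $n$ variables, given a black box for $f$ and the promise that $f$ has a small circuit of a given type. We give worst-case randomized algorithms that run in time $2^{n^{o(1)}}$ for polynomial-size circuits of any constant depth in characteristic zero, and for polynomial-size multilinear formulas of any depth. The time is quasipolynomial for constant-depth multilinear circuits and for multilinear read-once oblivious branching programs with unknown variable order. To our knowledge, no subexponential algorithm was known even for multilinear circuits of depth three. The method is a Nyström formula whose core comes from a two-sided sketch of an oversampled block. We apply it to a matrix of derivatives of $f$, where known rank lower bounds guarantee the oversampling. The formula expresses one derivative through lower ones, and the resulting differential equation determines $f$. The queries are nonadaptive, and the output is a general circuit that computes $f$ exactly.

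## 1. Introduction

Reconstruction is the algebraic counterpart of exact learning with membership queries, and is a central problem of algebraic complexity [23, Ch. 5]. Dense interpolation solves it with $\binom{n+d}{d}$ queries for polynomials of degree $d$. This is exponential in $n$ when $d\ge n$, however small the hidden circuit is.

The classical way to do better is through low rank. If $f$ has a narrow read-once oblivious branching program in a known variable order, then its coefficient matrix $A$ across each cut of that order satisfies
$$A=A(:,J)\,A(I,J)^{-1}A(I,:)$$
for small index sets $I,J$. This identity underlies the polynomial-time algorithms of [2, 16].

However, for most classes with known lower bounds there are no such cuts to follow. Superpolynomial lower bounds hold for multilinear formulas [20], constant-depth multilinear circuits [21] and general constant-depth circuits [17]. Each shows that a certain matrix fails to have full rank, but that matrix may still have very large rank. Whether these classes can be reconstructed in subexponential time in the worst case has, to our knowledge, remained open, already at depth three.

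Chen, Nakatsukasa, Narendran and Park [7] study the Nyström approximation $A\approx CMC^\top$ of a symmetric indefinite matrix, for which a prescribed intersection submatrix can be singular. They obtain the core $M$ from the two-sided sketched problem $\min_M\|X(A-CMC^\top)X^\top\|_F$, with more samples than the rank. When $X$ is a sampling matrix, a small block of $A$ then determines the core.

In this work we use a similar formula, in the case of zero residual, to predict an entry that has not been observed. Our matrices consist of derivatives of $f$. A rank lower bound says precisely that a small sketch of such a matrix is already oversampled. We deduce that its last entry is an explicit rational function of the other entries, with one formula valid at a generic point. We then solve this relation for $f$, starting from data at one random point.

The algorithms are improper: the output need not belong to the class of the hidden circuit. Finding a smallest circuit within the class is NP-hard even in special cases [3, 12].

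### 1.1. Related work

Worst-case algorithms for depth-three circuits, and for multilinear circuits of depth three or four, have required a bounded or very slowly growing top fan-in [4, 5, 14, 19, 22]. They have the advantage of returning circuits of the same or a similar shape. Klivans and Shpilka [16] allow any top fan-in at depth three, at a cost exponential in the fan-in of the product gates. Random multilinear formulas are reconstructed in [11]. Lower-bound techniques are turned into algorithms in [9, 15], under non-degeneracy assumptions on the circuit. For branching programs with unknown order, [3] finds the order for generic instances. Our results need no assumption of these kinds.

For Boolean circuits, Carmosino, Impagliazzo, Kabanets and Kolokolova [6] derive learning algorithms from natural proofs through the Nisan–Wigderson generator. Our results are algebraic analogues for rank-based proofs, obtained by a different route.

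Several ingredients are borrowed. Guo, Kumar, Saptharishi and Solomon [10] recover a polynomial degree by degree from a relation among its derivatives, in order to analyze a hitting-set generator. Theirs is the closest earlier argument that we know. Our recursion in Section 4.2 is the formal Cauchy–Kovalevskaya recursion, run on a low-dimensional subspace through the evaluation point as in Kaltofen and Trager [13]. The observation that a generic shift concentrates rank in low-order derivatives comes from [1, 8]. Formula (2.2) below is the generalized Nyström formula [18]. From [7] we take the presentation of the core as a two-sided sketch, but not the error bounds, since our identities are exact.

### 1.2. List of contributions

Let $s\ge n$ be the size of the hidden circuit.

1. *General reductions.* Theorems 4.4 and 4.8 turn rank deficiency of a matrix of derivatives into a reconstruction algorithm. The first uses a dense sketch of the variables, and the second uses subsets of coordinates.

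2. *Constant-depth circuits.* Theorem 4.6 reconstructs circuits of constant product-depth $\Delta$, in characteristic zero, in time
$$\exp\Bigl(2^{O_\Delta\left((\log s)^{1-4^{-\Delta}}\right)}\Bigr)=2^{s^{o(1)}}.$$

3. *Multilinear models.* Theorem 4.10 holds over every sufficiently large field. It reconstructs
   - multilinear formulas in time $n^{2^{O(\sqrt{\log s})}}$;
   - multilinear circuits of constant product-depth $\Delta$ in time $n^{O_\Delta((\log s)^{\Delta+1})}$;
   - multilinear read-once oblivious branching programs of width $q\ge2$ and unknown order in time $n^{O(\log q)}$, which is polynomial for constant width.

### 1.3. Notation

Throughout, $f\in\mathbb F[x_1,\dots,x_n]$ has degree at most $d$, with $n\ge2$ and $d\ge1$. The algorithms know the parameters of the class, and $\delta$ is their failure probability. Field operations, draws from a finite subset of $\mathbb F$, and queries have unit cost. Logarithms are to base two.

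We write $\partial_w$ for the derivative in direction $w$. For $S\subseteq[n]$ we put $\partial_S=\prod_{i\in S}\partial/\partial x_i$ and $x^S=\prod_{i\in S}x_i$. The rank of a polynomial matrix is taken over the field of fractions. The ring $\mathcal O$ consists of the rational functions of $u=(u_1,\dots,u_n)$ that are defined at $u=0$.

## 2. Preliminaries

This section states the two lower bounds that we cite and introduces the matrices to be completed.

### 2.1. Circuits and rank lower bounds

Circuits have product gates and linear-combination gates of unbounded fan-in. Size counts gates and wires. The *product-depth* is the largest number of product gates on a path, so $\Sigma\Pi\Sigma$ circuits have product-depth one. A circuit of size $s$ and product-depth $\Delta$ has degree at most $s^\Delta$. After merging consecutive sums, it unfolds into a formula of size $s^{O(\Delta)}$ and the same product-depth.

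A circuit or formula is *multilinear* if every gate computes a multilinear polynomial. A multilinear *read-once oblivious branching program* of width $q$ computes an entry of $M_1(x_{\pi(1)})\cdots M_n(x_{\pi(n)})$. Here $\pi$ is a permutation and the $M_i$ are $q\times q$ matrices with affine entries.

A *format* consists of block sizes $m_1,\dots,m_k$ and a set $J\subseteq[k]$. We put
$$r=\sum_j m_j,\qquad N_1=\prod_{j\in J}m_j,\qquad N_2=\prod_{j\notin J}m_j .$$
A polynomial in variables $y_{j,a}$, $a\in[m_j]$, is *set-multilinear* if each monomial contains exactly one variable from each block. Its coefficients form an $N_1\times N_2$ matrix, with rows indexed by $(a_j)_{j\in J}$ and columns by $(a_j)_{j\notin J}$. A circuit is set-multilinear if each gate is set-multilinear in some subset of the blocks.

**Lemma 2.1 (Limaye, Srinivasan and Tavenas [17]).** *Let $G$ be set-multilinear over a field of characteristic zero.*

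(i) *If $G$ has a circuit of size $L\ge kr$ and product-depth $\Delta$, then it has a set-multilinear circuit of size $k^{O(k)}L^{O(1)}$ and product-depth at most $2\Delta$.*

(ii) *Let $\ell\ge10k$ be an integer. Let $m_j=2^{\lfloor \ell/\sqrt2\rfloor}$ for $j\in J$ and $m_j=2^\ell$ for $j\notin J$. If $G$ has a set-multilinear formula of size $L$ and product-depth at most $\Delta$, then its coefficient matrix has rank at most*
$$\sqrt{N_1N_2}\;L\;2^{-\gamma\,\ell\,k^{1/(2^\Delta-1)}},$$
*where $\gamma>0$ is an absolute constant.*

For a multilinear polynomial in the variables $U=U_1\sqcup U_2$, the *coefficient matrix* has the coefficient of $x^{P\cup Q}$ in position $(P,Q)$, where $P\subseteq U_1$ and $Q\subseteq U_2$.

**Lemma 2.2 (Raz [20]).** *Over any field, let $g$ be multilinear in $2m$ variables. If its coefficient matrix is nonsingular for every partition into two sets of size $m$, then every multilinear formula for $g$ has size $m^{\Omega(\log m)}$.*

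### 2.2. Matrices of derivatives

**Definition 2.3 (dense sketch).** Given a format, let $w_{j,a}$ be vectors of $n$ new indeterminates each. Let $A(x,w)$ be the $N_1\times N_2$ matrix with entries
$$\partial_{w_{1,a_1}}\cdots\partial_{w_{k,a_k}}f(x).$$
Its last row and last column are those with all $a_j=m_j$. We call $f$ *deficient for the format* if $\operatorname{rank}A(x,w)<\min(N_1,N_2)$.

**Definition 2.4 (coordinate sampling).** Let $f$ be multilinear. For disjoint sets $U_1,U_2\subseteq[n]$ of size $m$, put
$$A_{U_1,U_2}(x)=\bigl[\partial_{P\cup Q}f(x)\bigr]_{P\subseteq U_1,\;Q\subseteq U_2}.$$
Its last row is $P=U_1$ and its last column is $Q=U_2$. We call $f$ *$m$-deficient* if every set of $2m$ indices has a partition $U_1\sqcup U_2$ for which this matrix is singular.

### 2.3. The two-sided sketched core

Separate the last row and column of a matrix by writing
$$A=\begin{pmatrix}B&b\\ \tilde b^{\top}&\theta\end{pmatrix}.\tag{2.1}$$
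We regard $B$ as the sampled block and $\theta$ as unobserved. Let $X$ have $\rho$ rows and $Y$ have $\rho$ columns, with $XBY$ invertible, and put
$$C=\begin{pmatrix}BY\\ \tilde b^\top Y\end{pmatrix},\qquad R=\begin{pmatrix}XB& Xb\end{pmatrix}.$$
We choose the core $M$ so that the two-sided sketch of $A-CMR$, taken on the sampled block, vanishes. This gives $M=(XBY)^{-1}$. The resulting prediction for $\theta$ is
$$\widehat\theta=\tilde b^\top Y(XBY)^{-1}Xb,\tag{2.2}$$
read as zero when $\rho=0$.

For a matrix $B$ of rank $\rho$ over $\mathbb F$, Gaussian elimination finds $X,Y$ with $XBY=I_\rho$. We call such a pair a *normalized sketch* of $B$.

## 3. Proposed algorithms

Both algorithms choose a random point $z$ and build a circuit with divisions for $f(z+u)$. Every divisor equals one at $u=0$, so the divisions can be removed at the end.

For the dense sketch, assume characteristic zero and put $T=\binom{d+r}{r}$. Let $V\in\mathbb F^{n\times r}$ have columns $v_{j,a}$, and expand
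$$g(y_0,y):=f(z+y_0u+Vy)=\sum_{i=0}^d y_0^i\,F_i(u,y).\tag{3.1}$$
Each $F_i$ is homogeneous of degree $i$ in $u$ and has degree at most $d-i$ in $y$. With $\partial_0=\partial/\partial y_0$, define
$$D_{j,a}=\frac{\partial}{\partial y_{j,a}}\quad(a<m_j),\qquad D_{j,m_j}=\frac{\partial}{\partial y_{j,m_j}}+\partial_0 .$$
For $h\in\mathcal O[y_0,y]$, let $A[h]$ be the matrix with entries $D_{1,a_1}\cdots D_{k,a_k}h$. Let $\widehat\theta[h]$ be the prediction (2.2) for this matrix, and set
$$\Psi(h)=\widehat\theta[h]-\bigl(D_{1,m_1}\cdots D_{k,m_k}-\partial_0^k\bigr)h.\tag{3.2}$$
We evaluate (3.2), after taking the derivatives, in the truncated ring
$$\mathcal T=\mathcal O[y_0,y]/(y_0,y)^{d+1}.$$

**Algorithm 3.1 (reconstruction with a dense sketch).**

*Input:* a black box for $f$, a degree bound $d$, a format, and $\delta$. *Output:* a circuit for $f$.

1. Draw the entries of $z$ and $V$ independently and uniformly from $\{1,\dots,\lceil dT/\delta\rceil\}$.
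2. Find $F_0,\dots,F_{k-1}$ by interpolation. If $k>d$, go to line 5.
3. Read the block $B(z,V)$ of $A(z,V)$ from the coefficients of $F_0$, and compute a normalized sketch $X,Y$ of it.
4. For $i=k,\dots,d$, put $g_{<i}=\sum_{l<i}y_0^lF_l$. Append gates that compute the coefficients of
$$F_i=\frac{(i-k)!}{i!}\,\bigl[y_0^{\,i-k}\bigr]\,\Psi(g_{<i}),$$
keeping the terms of degree at most $d-i$ in $y$.
5. Form $\sum_iF_i(u,0)$, remove divisions, and substitute $u=x-z$.

**Algorithm 3.2 (reconstruction with coordinate sampling).**

*Input:* a black box for a multilinear $f$, an integer $m$, and $\delta$. *Output:* a circuit for $f$.

1. Draw the entries of $z$ independently and uniformly from a subset of $\mathbb F$ of size at least $2^{m+1}n^{2m+1}/\delta$.
2. Find $\partial_Sf(z)$ for all $|S|\le2m$. Initialize $H_S=\partial_Sf(z)$ for $|S|<2m$.
3. For each set $U$ of size $2m$, find a partition for which $A_{U_1,U_2}(z)$ is singular. Compute a normalized sketch of its block $B(z)$.
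4. For $i=1,\dots,n$, append gates for the following two steps.
   - For each $U\ni i$ of size $2m$, compute $H_U$ by (2.2), using the partition and sketch chosen for $U$ and the entries $H_S$, $S\subsetneq U$.
   - For each $S\not\ni i$ with $|S|<2m$, replace $H_S$ by $H_S+u_iH_{S\cup\{i\}}$.
5. Take $H_\varnothing$, remove divisions, and substitute $u=x-z$.

**Complexity.** In line 2 of Algorithm 3.1 we interpolate $f(z+Vy+\sum_{l\in I}\eta_le_l)$ for each $I\subseteq[n]$ with $|I|<k$. These polynomials contain all coefficients of $F_0,\dots,F_{k-1}$. There are at most $n^k$ of them, each in at most $2r$ variables. Each is determined by its values at the nonnegative integer points of coordinate sum at most $d$, of which there are at most $\binom{d+2r}{d}\le T^2$.

If $k\le d$, then $N_1N_2\le\binom rk\le T$. An element of $\mathcal T$ has at most $(d+1)T\le T^2$ coefficients. Line 4 therefore adds $T^{O(1)}$ gates, and the total time is $(n^kT)^{O(1)}$.

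Algorithm 3.2 queries $f$ at the points $z+\sum_{i\in S}e_i$ with $|S|\le2m$, and finds the derivatives by inclusion–exclusion. It handles at most $n^{2m}$ pairs $(U_1,U_2)$, each with a matrix of order $2^m$. Its total time is $n^{O(m)}$.

Both totals include the removal of divisions (Lemma 4.2). In both algorithms the queries are nonadaptive.

## 4. Correctness of the algorithms

Section 4.1 proves two facts used by both algorithms. Sections 4.2 and 4.3 treat the dense sketch and coordinate sampling.

### 4.1. Exact completion and removal of divisions

Call a matrix *oversampled* if its last row is a linear combination of its other rows and its last column is a linear combination of its other columns.

**Lemma 4.1.** *Let $A$ be a matrix over a polynomial ring $\mathbb F[\xi]$, partitioned as in (2.1), that is oversampled over $\mathbb F(\xi)$. Then $\operatorname{rank}B=\operatorname{rank}A=:\rho$. Let $X$ and $Y$ be matrices over $\mathbb F$ with $\rho$ rows and $\rho$ columns, respectively. Substitute for $\xi$ elements of any commutative $\mathbb F$-algebra. If $XBY$ becomes invertible, then $\widehat\theta=\theta$ in that algebra.*

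*Proof.* Deleting the last row does not change the rank. In the remaining matrix the last column is still a combination of the others, so deleting it does not change the rank either.

The matrix
$$\begin{pmatrix}X&0\\0&1\end{pmatrix}A\begin{pmatrix}Y&0\\0&1\end{pmatrix}=\begin{pmatrix}XBY&Xb\\ \tilde b^\top Y&\theta\end{pmatrix}$$
has order $\rho+1$ and rank at most $\rho$. Its determinant is thus the zero polynomial, and remains zero under substitution. When $XBY$ is invertible, this determinant equals $\det(XBY)\,(\theta-\widehat\theta)$. ∎

**Lemma 4.2 (Strassen [24]).** *Suppose a circuit with $L$ binary operations, including divisions, computes a polynomial in $u$ of degree at most $d$. Suppose every divisor lies in $\mathcal O$ and equals one at $u=0$. Then a division-free circuit for the same polynomial can be built in time $O(Ld^2)$.*

*Proof.* Replace each gate by the homogeneous components of degrees $0,\dots,d$ of its Taylor series at zero. A sum or product costs $O(d^2)$ gates. If a divisor has components $h_0=1,h_1,\dots$, then its reciprocal has components $h'_0=1$ and $h'_l=-\sum_{i=1}^lh_ih'_{l-i}$. Finally, add the components of the output. ∎

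The only inverses in the algorithms are those of the matrices $XBY$. We will see that these reduce to the identity when $u$, and also $y_0$ and $y$ if present, are set to zero. Gaussian elimination without pivoting then has all its pivots reducing to one.

A pivot in $\mathcal T$ has the form $\pi_0+\pi'$, where $\pi_0\in\mathcal O$, $\pi_0(0)=1$ and $\pi'\in(y_0,y)$. Its inverse is $\pi_0^{-1}\sum_{l\le d}(-\pi'/\pi_0)^l$. Thus Lemma 4.2 applies to both algorithms.

### 4.2. Dense sketch

We first show that deficiency implies oversampling. The reason is that the sketch treats all rows alike.

**Lemma 4.3.** *If $f$ is deficient for a format, then $A(x,w)$ is oversampled.*

*Proof.* The rows are dependent over $\mathbb F(x,w)$, so some row $(a_j)_{j\in J}$ is a combination of the others. Exchange $w_{j,a_j}$ with $w_{j,m_j}$ for every $j\in J$. This is an automorphism of $\mathbb F(x,w)$. Applied entrywise, it permutes the rows of $A$ and sends the chosen row to the last one. Applying it to the linear relation shows that the last row is a combination of the others. The same argument with the blocks outside $J$ handles the last column. ∎

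**Theorem 4.4.** *Let $\mathbb F$ have characteristic zero, and let $f$ have degree at most $d$ and be deficient for a given format. With probability at least $1-\delta$, Algorithm 3.1 returns a circuit for $f$. Its running time is $\bigl(n^k\binom{d+r}{r}\bigr)^{O(1)}$.*

*Proof.* The time was bounded in Section 3. Since $f(z+u)=g(1,0)=\sum_iF_i(u,0)$, it suffices to show that line 4 computes the true $F_i$. We may assume $k\le d$.

By Lemmas 4.1 and 4.3, $A(x,w)$ and its block $B(x,w)$ have the same rank $\rho\le T$. Each entry has total degree at most $d$ in $(x,w)$, so a nonzero $\rho\times\rho$ minor of $B$ has degree at most $dT$. By the Schwartz–Zippel lemma, $B(z,V)$ has rank $\rho$ with probability at least $1-\delta$. Assume this from now on.

By the chain rule, $A[g]$ is obtained from $A(x,w)$ by the substitution
$$x=z+y_0u+Vy,\qquad w_{j,a}=v_{j,a}\ \ (a<m_j),\qquad w_{j,m_j}=v_{j,m_j}+u.$$
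Setting $u$, $y_0$ and $y$ to zero turns $XB[g]Y$ into $XB(z,V)Y=I_\rho$. Hence $XB[g]Y$ is invertible over the local ring $\mathcal T$. Lemma 4.1 gives $\widehat\theta[g]=D_{1,m_1}\cdots D_{k,m_k}g$, which by (3.2) means
$$\partial_0^kg=\Psi(g)\quad\text{in }\mathcal T.\tag{4.1}$$

Every entry of $A[h]$ other than the last applies $\partial_0$ to $h$ at most $k-1$ times. So does the operator $D_{1,m_1}\cdots D_{k,m_k}-\partial_0^k$.

Now let $k\le i\le d$, and suppose $F_0,\dots,F_{i-1}$ are correct. The difference $g-g_{<i}$ is divisible by $y_0^i$. Therefore all the derivatives that enter $\Psi(g)$ and $\Psi(g_{<i})$ agree modulo $y_0^{i-k+1}$. In particular, $XB[g_{<i}]Y$ also reduces to $I_\rho$ and is invertible. It follows from (4.1) that
$$\Psi(g_{<i})\equiv\Psi(g)=\partial_0^kg\pmod{y_0^{\,i-k+1}}.$$
The polynomial $\partial_0^kg$ has degree at most $d$ in $(y_0,y)$, so truncation loses none of its terms. Its coefficient of $y_0^{i-k}$ is $\frac{i!}{(i-k)!}F_i$. Line 4 thus computes $F_i$, which completes the induction. ∎

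It remains to find a small format for constant-depth circuits.

**Lemma 4.5.** *Fix $\Delta\ge1$ and let $s\ge n$. There is an explicit format with*
$$k=O_\Delta\bigl((\log s)^{1-4^{-\Delta}}\bigr),\qquad r\le2^{11k},$$
*for which every polynomial with a circuit of size $s$ and product-depth $\Delta$, in characteristic zero, is deficient.*

*Proof.* Take $k\ge2$, $\ell=10k$, and block sizes as in Lemma 2.1(ii). Then $r\le k2^{10k}\le 2^{11k}$. Build $J$ one block at a time, adding a row block when the current $N_1$ is at most the current $N_2$, and a column block otherwise. The ratio $N_1/N_2$ stays in $[2^{-\ell},2^\ell]$, so
$$\min(N_1,N_2)\ge2^{-5k}\sqrt{N_1N_2}.\tag{4.2}$$

Work over $\mathbb K=\mathbb F(x,w)$ and put
$$G_0(y)=f\Bigl(x+\sum_{j,a}y_{j,a}w_{j,a}\Bigr).$$
This polynomial has a circuit over $\mathbb K$ of size $O(s+nr)$ and product-depth $\Delta$. Its set-multilinear part $G$ has coefficient matrix $A(x,w)$.

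Put $d=s^\Delta$. The homogeneous part $G_1$ of degree $k$ of $G_0$ is a linear combination of $G_0(\lambda y)$ for $\lambda=0,\dots,d$. A monomial of degree $k$ that meets every block is set-multilinear, so
$$G=\sum_{I\subseteq[k]}(-1)^{k-|I|}\,G_1\big|_{y_{j,a}=0\text{ for }j\notin I}.$$
Hence $G$ has a circuit of size $O(2^kd(s+nr))$ and product-depth $\Delta$. Apply Lemma 2.1(i) and unfold the result. We obtain a set-multilinear formula for $G$ of product-depth at most $2\Delta$ and size $L$, where
$$\log L\le c_\Delta(k\log k+\log s)$$
for a constant $c_\Delta$.

Let $\mu=1/(4^\Delta-1)$. By Lemma 2.1(ii) and (4.2), $f$ is deficient whenever
$$c_\Delta(k\log k+\log s)+5k<10\gamma\,k^{1+\mu}.$$
This holds for $k=\lceil c'_\Delta(\log s)^{1/(1+\mu)}\rceil$ with a sufficiently large constant $c'_\Delta$. Finally, $1/(1+\mu)=1-4^{-\Delta}$. ∎

**Theorem 4.6.** *Fix $\Delta\ge1$, and let $\mathbb F$ have characteristic zero. Suppose $f$ has a circuit of size $s\ge n$ and product-depth $\Delta$. From nonadaptive queries to $f$, one can compute a circuit for $f$, with probability at least $1-\delta$, in time*
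$$\exp\Bigl(2^{O_\Delta\left((\log s)^{1-4^{-\Delta}}\right)}\Bigr).$$
*For $s=n^{O(1)}$ this is $2^{n^{o(1)}}$.*

*Proof.* Apply Theorem 4.4 with $d=s^\Delta$ and the format of Lemma 4.5. We have $n^k\le s^r$ and $\binom{d+r}{r}\le(d+1)^r$. The logarithm of the running time is therefore $O_\Delta(r\log s)$, which is $2^{O_\Delta((\log s)^{1-4^{-\Delta}})}$. ∎

### 4.3. Coordinate sampling

A dense change of variables destroys multilinearity, so for multilinear models we sample coordinates. The generic base point now plays the role that symmetry played in Lemma 4.3.

**Lemma 4.7.** *Let $f$ be multilinear and $U=U_1\sqcup U_2$, with $|U_1|=|U_2|=m$. Let $A_0$ be the coefficient matrix of $f$, viewed as a polynomial in the variables of $U$ over $\mathbb K=\mathbb F(x_i:i\notin U)$. Then $A_{U_1,U_2}(x)$ has the same rank as $A_0$. If it is singular, then it is oversampled.*

*Proof.* Differentiating the expansion of $f$ gives
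$$A_{U_1,U_2}(x)=\Lambda_1A_0\Lambda_2^\top,\qquad \Lambda_j=\bigotimes_{i\in U_j}\begin{pmatrix}1&x_i\\0&1\end{pmatrix}.$$
The inverse of $\Lambda_j$ is obtained by negating the variables. The two ranks therefore agree.

Suppose $A_0$ is singular, and choose a nonzero vector $\lambda$ over $\mathbb K$ with $\lambda^\top A_0=0$. Then $\lambda^\top\Lambda_1^{-1}$ lies in the left kernel of $A_{U_1,U_2}(x)$. Its last coordinate is
$$\sum_{P\subseteq U_1}(-1)^{|U_1\setminus P|}\,\lambda_P\,x^{U_1\setminus P}.$$
This is nonzero, because the monomials are distinct and the $\lambda_P$ do not involve the variables of $U$. Hence the last row is a combination of the others. A vector in the right kernel of $A_0$ gives the same conclusion for the last column. ∎

**Theorem 4.8.** *Let $f$ be multilinear and $m$-deficient, and let $|\mathbb F|\ge2^{m+1}n^{2m+1}/\delta$. With probability at least $1-\delta$, Algorithm 3.2 returns a circuit for $f$. Its running time is $n^{O(m)}$.*

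*Proof.* There are at most $n^{2m}$ pairs $(U_1,U_2)$. For each, consider $A_{U_1,U_2}$ and its block $B$. Their minors have degree at most $2^mn$. By the Schwartz–Zippel lemma and a union bound, with probability at least $1-\delta$ all these matrices have the same rank at $z$ as over $\mathbb F(x)$. Assume this event.

Since $f$ is $m$-deficient, line 3 finds a partition of each $U$. The chosen matrix is singular over $\mathbb F(x)$, and hence oversampled by Lemma 4.7. By Lemma 4.1 its rank equals that of $B(z)$, so the normalized sketch has the size required in that lemma.

Put $p_i=z+(u_1,\dots,u_i,0,\dots,0)$. We claim that after round $i$ of line 4,
$$H_S=\partial_Sf(p_i)\qquad\text{for all }|S|<2m.$$
This holds for $i=0$. Suppose it holds for $i-1$, and let $U\ni i$ have size $2m$.

All entries of the matrix for $U$ except the last are derivatives $\partial_Sf$ with $S\subsetneq U$. Their values at $p_{i-1}$ are therefore available. The matrix $XB(p_{i-1})Y$ equals the identity at $u=0$, so it is invertible over $\mathcal O$. Lemma 4.1 shows that the algorithm computes $H_U=\partial_Uf(p_{i-1})$.

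Since $f$ is multilinear, $\partial_Sf$ does not depend on $x_i$ when $i\in S$. When $i\notin S$,
$$\partial_Sf(p_i)=\partial_Sf(p_{i-1})+u_i\,\partial_{S\cup\{i\}}f(p_{i-1}).$$
This is the update in line 4, and the claim follows. At the end $H_\varnothing=f(z+u)$, and Lemma 4.2 completes the proof. ∎

We now bound $m$ for each model. Part (ii) follows the method of Raz and Yehudayoff [21]; we include the proof.

**Lemma 4.9.** *Let $s\ge2$. A polynomial $f$ is $m$-deficient, for an explicit $m$, in each of the following cases.*

(i) *$f$ has a multilinear formula of size $s$, and $m=2^{O(\sqrt{\log s})}$.*

(ii) *$f$ has a multilinear circuit of size $s$ and constant product-depth $\Delta$, and $m=O_\Delta((\log s)^{\Delta+1})$.*

(iii) *$f$ has a multilinear read-once oblivious branching program of width $q$ in some order, and $m=\lfloor\log q\rfloor+1$.*

*Proof.* Fix $U$ of size $2m$ and regard the other variables as constants in $\mathbb K$. This preserves multilinearity and does not increase size or depth. By Lemma 4.7, it suffices to find a balanced partition of $U$ for which $A_0$ is singular.

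For (i), choose $m$ so that the bound of Lemma 2.2 exceeds $s$.

For (iii), let $U_1$ consist of the first $m$ variables of $U$ in the hidden order. Split the matrix product after the last of them. This writes $f$ as a sum of $q$ products, each of a polynomial free of $U_2$ and a polynomial free of $U_1$. Hence $\operatorname{rank}A_0\le q<2^m$.

For (ii), unfold the circuit into a formula of size $s'=s^{O(\Delta)}$, and let $t\ge3$ be an integer. We claim that a multilinear formula of product-depth at most $\Delta$, on a variable set $W$ with $|W|\ge t^{\Delta+1}$, is a sum of terms of the following two types, with no more terms than leaves.

- (a) A product of $t$ polynomials, on nonempty sets that partition $W$.
- (b) An affine function on a set of at least $t$ variables, times a polynomial in the remaining variables.

For $\Delta=0$ the formula has type (b). For $\Delta\ge1$ it is a linear combination of leaves, which have type (b), and of topmost product gates. Consider such a gate computing a nonzero polynomial. Its children depend on disjoint sets of variables, and we enlarge these sets to a partition of $W$.

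If at least $t$ parts are nonempty, grouping factors gives type (a). Otherwise some child has a part $W'$ with $|W'|\ge t^\Delta$. Set the variables outside $W'$ to zero in that child's subformula, which does not change its polynomial, and apply induction. Multiplying the resulting terms by the other children preserves both types. This proves the claim.

Take $m=t^{\Delta+1}$ and $W=U$. The rank of the coefficient matrix is multiplicative over factors on disjoint variables. A factor on $p$ variables has rank at most $2^{p/2}$, and at most $2^{(p-1)/2}$ if its variables are split unevenly. An affine factor has rank at most two. So a term of type (b) always has rank at most $2^{m+1-t/2}\le2^{m-t/8}$.

Now assign each variable of $U$ to a side independently and uniformly. The $t$ factors of a term of type (a) are split unevenly independently, each with probability at least $1/2$. By Hoeffding's inequality, at least $t/4$ of them are uneven, except with probability $e^{-t/8}$. In that case the term has rank at most $2^{m-t/8}$.

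The partition is balanced with probability at least $1/(2m+1)$. Choose $t=O_\Delta(\log s)$ so that
$$s'(2m+1)e^{-t/8}<1\qquad\text{and}\qquad s'2^{-t/8}<1.$$
Then some balanced partition satisfies the rank bound for every term. For that partition, $\operatorname{rank}A_0\le s'2^{m-t/8}<2^m$. ∎

**Theorem 4.10.** *Over every sufficiently large field, nonadaptive queries suffice to compute a circuit for $f$, with probability at least $1-\delta$, in time*

(i) *$n^{2^{O(\sqrt{\log s})}}$, if $f$ has a multilinear formula of size $s$;*

(ii) *$n^{O_\Delta((\log s)^{\Delta+1})}$, if $f$ has a multilinear circuit of size $s$ and constant product-depth $\Delta$;*

(iii) *$n^{O(\log q)}$, if $f$ has a multilinear read-once oblivious branching program of width $q\ge2$ in an unknown order.*

*Proof.* Combine Theorem 4.8 with Lemma 4.9. ∎

**Remark 4.11 (small fields).** The required field size is the one in Theorem 4.8. For a smaller finite field, the theorem applies if the black box accepts points from an extension of degree $O(m\log n+\log(1/\delta))$. The output circuit then has constants in that extension.

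## 5. Examples

We report no numerical experiments. Two small cases show what the algorithms do.

**Hessians of low rank.** Take $k=2$, $J=\{1\}$ and $m_1=m_2=m$. Then $A(x,w)$ is a two-sided sketch of the Hessian of $f$, a symmetric matrix that over the reals is in general indefinite. The polynomial is deficient exactly when its Hessian has rank less than $m$. Equation (4.1) says that the Nyström formula predicts the second derivative in the direction $u$. Theorem 4.4 then reconstructs $f$ in time $\bigl(n\binom{d+2m}{d}\bigr)^{O(1)}$.

**Products of univariate factors.** Let $f=\prod_i(1+\alpha_ix_i)$ and $m=1$. For $i\ne j$, the matrix
$$\begin{pmatrix}f&\partial_{\{j\}}f\\ \partial_{\{i\}}f&\partial_{\{i,j\}}f\end{pmatrix}$$
is singular, and (2.2) gives $H_{\{i,j\}}=H_{\{i\}}H_{\{j\}}/H_\varnothing$. Round $i$ of Algorithm 3.2 multiplies $H_\varnothing$ and every $H_{\{j\}}$ with $j\ne i$ by
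$$1+u_i\frac{H_{\{i\}}}{H_\varnothing}=\frac{1+\alpha_i(z_i+u_i)}{1+\alpha_iz_i}.$$
After $n$ rounds, $H_\varnothing=f(z+u)$.

## 6. The use of AI assistance

This paper, including its proofs, was written by an AI system and has not been checked by a human referee. Apart from the Schwartz–Zippel lemma and Hoeffding's inequality, the arguments rely on two published results, stated as Lemmas 2.1 and 2.2. The account of earlier work is to the best of the author's knowledge and may omit recent preprints.
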